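\documentclass[11pt]{amsart}
\usepackage{amssymb,enumerate}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\newtheorem{question}[theorem]{Question}
\numberwithin{equation}{section}
\newcommand{\abs}[1]{\lvert#1\rvert}
\newcommand{\norm}[1]{\lVert#1\rVert}
\newcommand{\C}{\mathbb C}
\newcommand{\R}{\mathbb R}
\newcommand{\D}{\mathbb D}
\newcommand{\PP}{\mathbf P}
\newcommand{\Sm}{\mathbf S}
\newcommand{\id}{\mathrm{id}}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\Lip}{Lip}
\DeclareMathOperator{\ex}{ex}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}
\DeclareMathOperator{\Log}{Log}
\def\le{\leqslant}
\def\ge{\geqslant}

\begin{document}

\title[Planar bi-Lipschitz mappings]{Planar bi-Lipschitz mappings: isotopy and factorization}
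\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
A quasiconformal mapping of the plane is a composition of mappings with small dilatation. Whether the same holds for bi-Lipschitz mappings is a long-standing problem. We prove that it does: every $L$-bi-Lipschitz homeomorphism of the plane is a composition of at most $C(L)/\varepsilon$ homeomorphisms, each of them $(1+\varepsilon)$-bi-Lipschitz. The proof rests on a conformally natural analogue of harmonic replacement.
\end{abstract}
\maketitle
\tableofcontents

\section{Introduction}

A homeomorphism $f\colon\C\to\C$ is \emph{$L$-bi-Lipschitz} if
\begin{equation}
L^{-1}\abs{x-y}\le\abs{f(x)-f(y)}\le L\abs{x-y},\qquad x,y\in\C .
\end{equation}
These are the deformations of bounded strain studied by John~\cite{Jo}. The \emph{factorization problem} asks whether, for every $\varepsilon>0$, one can write
\begin{equation}\label{fact}
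f=\phi_N\circ\dots\circ\phi_1,\qquad\text{each $\phi_i$ being $(1+\varepsilon)$-bi-Lipschitz.}
\end{equation}
The problem dates back at least to the work of Freedman and He~\cite{FH}. Its quasiconformal counterpart is classical. One multiplies the Beltrami coefficient $\mu_f=f_{\bar z}/f_z$ by $s\in[0,1]$ and solves the resulting equations~\cite{AIM}. A single example shows that neither this method nor linear interpolation produces~\eqref{fact}.

\begin{example}
The logarithmic spiral $f(z)=z\abs z^{i\alpha}$, $\alpha>0$, is bi-Lipschitz. The mapping with Beltrami coefficient $s\mu_f$ is
\[
z\abs z^{\beta},\qquad \beta=\frac{2is\alpha}{2+i(1-s)\alpha}.
\]
For $0<s<1$ we have $\re\beta>0$, so this mapping is not bi-Lipschitz. The average $\frac12(\id+f)$ collapses infinitely many circles to the origin.
\end{example}

The spiral does factor, and Freedman and He showed that it requires unexpectedly many factors. Gutlyanski\u{\i} and Martio~\cite{GM} obtained sharp bounds of this kind from rotation estimates; see also~\cite{AIPS}. Fletcher and Markovic~\cite{FM} factored $C^1$ diffeomorphisms of spheres, and Fletcher and Vellis~\cite{FV} treated a class of multitwists about Cantor sets. The closest general result known to us is due to David, Romney and Schul~\cite{DRS}. Using a corona decomposition, they factor a bi-Lipschitz embedding of a cube, in any dimension, outside a set of small measure.

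We solve the planar problem, with no exceptional set and no assumption of smoothness.

\begin{theorem}\label{main}
For every $L\ge1$ there is a constant $C=C(L)$ with the following property. Every sense-preserving $L$-bi-Lipschitz homeomorphism $f\colon\C\to\C$ admits an isotopy $f_s$, $0\le s\le1$, such that $f_0=\id$, $f_1=f$, and
\begin{equation}\label{length}
f_s\circ f_{s'}^{-1}\ \text{ is $e^{C\abs{s-s'}}$-bi-Lipschitz for all $s,s'\in[0,1]$.}
\end{equation}
\end{theorem}

\begin{corollary}\label{cor}
Let $0<\varepsilon\le1$. Every $L$-bi-Lipschitz homeomorphism of $\C$, or of the sphere $\mathbb S^2$ with the chordal metric, is a composition of at most $C(L)/\varepsilon$ homeomorphisms that are $(1+\varepsilon)$-bi-Lipschitz.
\end{corollary}

The order $1/\varepsilon$ is best possible, since the composition~\eqref{fact} is $(1+\varepsilon)^N$-bi-Lipschitz.

\subsection{Replacement}
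Our construction resembles a method of Cristina, Iwaniec, Kovalev and Onninen~\cite[\S\S2, 4]{CIKO}. Linear variations of a homeomorphism need not be injective. To improve a mapping without losing its topological properties, they keep it on a closed set and replace it, on each complementary cell, by the harmonic mapping with the same boundary values. The Rad\'o--Kneser--Choquet theorem makes the replacement a diffeomorphism.

That theorem requires the images of the cells to be convex, whereas our closed sets are dictated by $f$. We make our replacement in the hyperbolic metric. The counterpart of the Poisson integral is the barycentric extension of Douady and Earle~\cite{DE}, which is also an average of the boundary values with respect to harmonic measure. Earle and McMullen~\cite{EM} used this extension to construct quasiconformal isotopies. We combine their construction with smoothing. As a result, a homotopy that is nondegenerate only relative to a closed set can be replaced by a bi-Lipschitz isotopy of the plane (Proposition~\ref{isotopy}).

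\subsection{Outline of the proof}
We construct bi-Lipschitz mappings $g_k\to f$, where $g_k$ is smooth at a variable scale $r_k(x)$ and equals $f$ where $r_k=0$. There are three ingredients.
\begin{itemize}
\item Refinement (\S\ref{secref}). The mappings $g_k$ and $g_{k+1}$ are joined by an isotopy of bounded length. We interpolate linearly on a set where no chord is reversed, and use replacement elsewhere.
\item Thinness (\S\ref{secthin}). For large $K$, the set $\{r_{k+K}>0\}$ meets every Lipschitz graph in a small proportion of its length, at the scale $r_k$. It therefore carries the width functions of Alberti, Cs\"ornyei and Preiss~\cite{ACP}.
\item Resetting (\S\ref{secreset}). We group the isotopies into blocks of $K$ and run every second block at the same time. The width functions of the remaining blocks restore the metric tensor, so that distortion does not accumulate. Two such rounds lead from $f$ to the identity.
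\end{itemize}

\section{Preliminaries}

Until the proof of Corollary~\ref{cor}, all homeomorphisms preserve orientation. We write $B(x,t)$ for the closed disk and $I$ for the identity matrix. The letter $C$ denotes constants that depend only on the constants in the statement at hand, and $A\asymp A'$ means $A/C\le A'\le CA$. We use the following standard facts; see~\cite{AIM} for the quasiconformal theory.
\begin{enumerate}[(F1)]
\item Two Lipschitz mappings that agree on a measurable set have the same differential almost everywhere on it.
\item Suppose $u\colon\C\to\C$ is Lipschitz, $\det Du\ge c>0$ a.e., and $u$ is at bounded distance from a homeomorphism. Then $u$ is a bi-Lipschitz homeomorphism, with a constant depending only on $c$ and $\Lip u$. Indeed, $u$ is a proper quasiregular mapping of degree one.
\item $K$-quasiconformal mappings of $\C$ are quasisymmetric, with a control function of power type. Those fixing $0$ and $1$ form a compact family. So do the $K$-quasiconformal self-mappings of $\overline\D$ fixing $0$ and $1$.
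\end{enumerate}

\subsection{Gauges}
A \emph{gauge} is a bounded $1$-Lipschitz function $a\colon\C\to[0,\infty)$. We put $\Omega_a=\{a>0\}$. This set is covered, with bounded overlap, by disks $B(x_i,a(x_i)/100)$ that carry a smooth partition of unity with
\begin{equation}\label{partition}
\abs{D^m\varphi_i}\le C_m\,a(x_i)^{-m}.
\end{equation}
Let $X(x,s)$ be a matrix field, smooth in $x\in\Omega_a$, and continuous and piecewise smooth in a parameter $s$. We define
\[
\norm X_a=\sup_{x\in\Omega_a,\ s}\Big(\abs X+a\abs{DX}+a^2\abs{D^2X}+\abs{\partial_sX}+a\abs{\partial_sDX}\Big).
\]
The same notation is used when $X$ does not depend on $s$. Note that $\norm{XY}_a\le C\norm X_a\norm Y_a$, and that $\norm X_b\le\norm X_a$ if $b\le a$.

\begin{definition}
Let $b\le a$ be gauges. An \emph{$M$-family between $a$ and $b$} consists of $M$-bi-Lipschitz homeomorphisms $\psi_s$ of $\C$, $0\le s\le T$, smooth in $\Omega_b$, such that
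\begin{gather*}
\abs{\psi_s-\id}\le Ma,\qquad\abs{\psi_s-\psi_{s'}}\le M\abs{s-s'}\,a,\\
\Lip(\psi_s-\psi_{s'})\le M\abs{s-s'},\qquad\norm{D\psi}_b\le M .
\end{gather*}
It is an \emph{$M$-isotopy} if $\psi_0=\id$, and an \emph{$M$-map} if it does not depend on $s$.
\end{definition}

If $\psi$ is $M$-bi-Lipschitz and $\abs{\psi-\id}\le Ma$, then $\abs{\psi^{-1}-\id}\le M^2a$. Hence
\begin{equation}\label{compar}
a\circ\psi\asymp a .
\end{equation}
For a symmetric matrix field $X$ we write $\psi^*X=D\psi^{\mathsf T}(X\circ\psi)D\psi$, with the same value of $s$ in $\psi$ and $X$. The chain rule and~\eqref{compar} give the next lemma.

\begin{lemma}\label{pullback}
Let $\psi$ be an $M$-family between $a$ and $b$. Suppose $\norm X_a\le N$ and $X\ge I/N$ in $\Omega_a$. Then $\norm{\psi^*X}_b\le C$, and for all $s,s'$ we have, a.e.\ in $\Omega_a$,
\[
I/C\le(\psi^*X)_s\le CI,\qquad\abs{(\psi^*X)_s-(\psi^*X)_{s'}}\le C\abs{s-s'}.
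\]
Here $C=C(M,N)$.
\end{lemma}

\subsection{Smoothing}
Given a gauge $d$, use~\eqref{partition} to obtain a function $\tilde d$, smooth in $\Omega_d$, with $d/20\le\tilde d\le d/10$ and $\abs{D^m\tilde d}\le C_md^{1-m}$. Let $\varphi$ be a radial mollifier supported in $\D$. For $0<t\le1$ define
\[
\Sm_d^tu(x)=\int u\big(x+t\tilde d(x)z\big)\,\varphi(z)\,dz .
\]
This operator preserves affine mappings and leaves $u$ unchanged outside $\Omega_d$. It satisfies $\Lip\Sm_d^tu\le C\Lip u$. Differentiating the kernel, we find that for every affine $A$,
\begin{equation}\label{moll}
\abs{D^m(\Sm^t_du-A)(x)}\le C\,(td(x))^{-m}\sup_{B(x,td(x)/2)}\abs{u-A},\qquad x\in\Omega_d,\quad m\le3.
\end{equation}
In particular, $\abs u\le\delta d$ implies $\Lip\Sm_d^tu\le C\delta/t$. The constants here are absolute.

\section{Barycentric replacement}

\begin{definition}
Let $d$ be a gauge. A closed set $V\supset\{d=0\}$ is an \emph{$(M,d)$-net} if
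\begin{enumerate}[(N1)]
\item $\dist(p,V\setminus\{p\})\ge d(p)/M$ for every $p\in V\cap\Omega_d$;
\item for every $x\in\Omega_d$ the disk $B(x,Md(x))$ contains two points of $V$ whose distance is at least $d(x)/M$.
\end{enumerate}
\end{definition}

Throughout this section $V$ is an $(M,d)$-net. If $\theta$ is $K$-quasiconformal and fixes $V$ pointwise, then (N2) and (F3), applied to $\theta$ and $\theta^{-1}$, yield
\begin{equation}\label{fixV}
\abs{\theta-\id}\le Cd,\qquad d\circ\theta\asymp d,\qquad
\frac{\abs{\theta(x)-\theta(y)}}{d(x)}\le C\Big(\frac{\abs{x-y}}{d(x)}\Big)^{\alpha}.
\end{equation}
The last inequality holds for $0<\abs{x-y}\le d(x)$, with $\alpha=\alpha(K)>0$.

\subsection{The replacement operator}
Douady and Earle~\cite{DE} assign to each homeomorphism $\phi$ of $\partial\D$ a homeomorphic extension $\ex\phi$ to $\overline\D$, which is a diffeomorphism of $\D$. It has the following properties.
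\begin{itemize}
\item We have $\ex\id=\id$, and $\ex$ commutes with composition on either side with conformal automorphisms of $\D$.
\item If $\phi_n$ converge uniformly to a homeomorphism $\phi$, then $\ex\phi_n\to\ex\phi$ uniformly and in $C^1_{\rm loc}(\D)$.
\item If $\phi$ has a $K$-quasiconformal extension, then $\ex\phi$ is $K^*$-quasiconformal, where $K^*$ depends only on $K$.
\end{itemize}

Let $u\colon\C\to\C$ be $K$-quasiconformal. For each component $U$ of $\C\setminus V$, lift $u\colon U\to u(U)$ to a mapping $\tilde u\colon\D\to\D$ of the universal covers. Write $\ex\tilde u$ for the extension of its boundary values. It descends to a diffeomorphism $U\to u(U)$. We define the \emph{replacement} $\PP u$ to be this diffeomorphism on each $U$, and to be $u$ on $V$. Put
\[
\theta_u=u^{-1}\circ\PP u .
\]
By compactness, $\theta_u$ moves the points of $U$ a bounded hyperbolic distance. The hyperbolic metric of $U$ dominates that of $\C\setminus\{p,q\}$ for any two points $p,q\in V$. Hence $\theta_u$ is continuous at the points of $V$, and is a homeomorphism of $\C$. By Rickman's lemma~\cite{Ri}, a homeomorphism that is the identity on a closed set and $K'$-quasiconformal off it is $K'$-quasiconformal. Thus $\theta_u$ and $\PP u$ are $C(K)$-quasiconformal, and~\eqref{fixV} applies to $\theta_u$.

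\begin{lemma}\label{cont}
Let $u,u'$ be $K$-quasiconformal, and let $u'\circ u^{-1}$ be $(1+\delta)$-quasiconformal. Then
\[
\abs{\theta_u-\theta_{u'}}+\abs{\theta_u^{-1}-\theta_{u'}^{-1}}\le o(1)\,d\qquad\text{as }\delta\to0,
\]
where $o(1)$ depends only on $\delta,K,M$.
\end{lemma}

\begin{proof}
Let $y\in U$, and let $\pi\colon\D\to U$ be a covering with $\pi(0)=y$. Choose the coverings of $u(U)$ and $u'(U)$ so that $\tilde u$ and $\tilde u'$ fix $0$ and $1$. These lifts are uniformly close when $\delta$ is small. The points $(\tilde u^{-1}\circ\ex\tilde u)^{\pm1}(0)$ depend continuously on $\tilde u$, which ranges over a compact family. They therefore lie in a fixed compact subdisk of $\D$, and they change by $o(1)$ when $u$ is replaced by $u'$. On this subdisk $\abs{\pi'}\le Cd(y)$ by Schottky's theorem, because $\pi$ omits the two points in (N2).
\end{proof}

Consider a class of uniformly quasiconformal mappings, each given together with a gauge. We call the class \emph{asymptotically affine} if the following holds. Whenever $(u_n,d_n)$ are in the class and $t_n/d_n(x_n)\to0$, every locally uniform limit of
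\[
z\mapsto\frac{u_n(x_n+t_nz)-u_n(x_n)}{u_n(x_n+t_n)-u_n(x_n)}
\]
is $\R$-linear. In each application the class consists of all instances of a construction with given constants. By~\eqref{fixV}, mappings $\theta$ that fix $V$ carry such sequences of disks $B(x_n,t_n)$ to sequences of the same kind. Consequently, if the mappings $u$ are asymptotically affine, then the mappings $\theta$ are so if and only if the compositions $u\circ\theta$ are.

\begin{lemma}\label{affine}
For given $K$ and $M$, the replacements $\PP u$ are asymptotically affine.
\end{lemma}

\begin{proof}
Normalize so that $x_n=0$, $d_n(0)=1$, and $u_n$ fixes $0$ and $1$. After passing to a subsequence, there are two cases.

\textbf{Case 1.} $\dist(0,V_n)\ge c>0$. Let $U_n$ be the component of $\C\setminus V_n$ containing $0$. Let $\pi_n$ and $\hat\pi_n$ be coverings of $U_n$ and $u_n(U_n)$ that fix $0$. By (N2), (F3) and Montel's theorem they form normal families. Their derivatives at $0$ are bounded below, since both domains contain a fixed disk about $0$. So, along a subsequence, they converge to locally univalent functions. The lifts $\tilde u_n$ that fix $0$ also converge along a subsequence. Since $\PP u_n\circ\pi_n=\hat\pi_n\circ\ex\tilde u_n$, the mappings $\PP u_n$ converge in $C^1$ near $0$ to a local diffeomorphism. As $t_n\to0$, the limit in question is linear.

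\textbf{Case 2.} There are points $p_n\in V_n$ with $p_n\to0$. By (N1), a punctured disk of fixed radius about $p_n$ misses $V_n$. Let $y_n\to0$ with $y_n\ne p_n$. The circle about $p_n$ through $y_n$ has hyperbolic length tending to $0$. Use the upper half-plane as the covering space, with $i$ lying over $y_n$ and over $u_n(y_n)$, and with $\infty$ corresponding to the punctures. Then
\[
\tilde u_n(i)=i,\qquad\tilde u_n(z+\tau_n)=\tilde u_n(z)+\tau_n',\qquad0<\tau_n\to0 .
\]
Every limit of $\tilde u_n$ is thus affine on $\R$, and so every limit of $\ex\tilde u_n$ is conformal. Hence the Beltrami coefficient of $\PP u_n$ at $y_n$ tends to $0$. Since $y_n$ was arbitrary, the limit in question is conformal, and therefore linear.
\end{proof}

\begin{lemma}\label{smooth}
Let $u=H\circ\Theta$, where $H$ is $M$-bi-Lipschitz and $\Theta$ is $K$-quasiconformal and fixes $V$. Suppose $u$ belongs to an asymptotically affine class. Then there is $t_0>0$, depending only on $M$, $K$ and the class, such that for $t\le t_0$ the mapping $\Sm^t_du$ is $C$-bi-Lipschitz and
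\[
\abs{\Sm^t_du-H}\le Cd,\qquad\norm{D\Sm^t_du}_d\le C,\qquad C=C(M,K,t).
\]
\end{lemma}

\begin{proof}
We have $\abs{u-H}\le Cd$ by~\eqref{fixV}. This gives the two displayed estimates and a Lipschitz bound. Let $\delta>0$. If $t$ is small, then for every $x\in\Omega_d$ there is a $KM^2$-quasiconformal affine mapping $A$ with $\abs{u-A}\le\delta\abs{DA}\,td(x)$ on $B(x,td(x))$. Applying~\eqref{fixV} to $\Theta^{-1}$, we see that $\abs{DA}\ge1/C$. If $\delta$ is small in terms of $KM^2$, then~\eqref{moll} gives $\det D\Sm^t_du(x)\ge1/C$. Outside $\Omega_d$ we have $\Sm^t_du=H$. It remains to apply (F1) and (F2).
\end{proof}

\subsection{Approximation}
From now on $f$ is the mapping of Theorem~\ref{main}. Approximation results of the following type go back to Tukia and V\"ais\"al\"a~\cite{TV}; see also~\cite{DP}.

\begin{proposition}\label{approx}
There is $L_1=L_1(L)\ge L$ such that for every gauge $r$ one can find an $L_1$-bi-Lipschitz homeomorphism $g$, smooth in $\Omega_r$, with
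\[
\abs{g-f}\le r,\qquad\norm{Dg}_r\le L_1 .
\]
\end{proposition}

\begin{proof}
Given a gauge $d$, add to $\{d=0\}$ a maximal subset of $\Omega_d$ whose points satisfy $\abs{p-q}\ge\frac1{10}\max(d(p),d(q))$. Each $x$ lies within $d(x)/9$ of the resulting set, which is therefore a $(10,d)$-net. Lemmas~\ref{affine} and~\ref{smooth} apply to $\PP f=f\circ\theta_f$, with constants independent of $d$. Take $d=r/C$ with $C=C(L)$ large.
\end{proof}

We call $g$ an \emph{approximant at scale $r$}. If $g$ and $g'$ are approximants at scales $r\ge r'$, then by~\eqref{compar} and the chain rule,
\begin{equation}\label{quot}
\abs{g^{-1}\circ g'-\id}\le2L_1r,\qquad g^{-1}\circ g'\text{ is a $C(L)$-map between $r$ and $r'$.}
\end{equation}

\subsection{From homotopy to isotopy}

\begin{proposition}\label{isotopy}
Let $d\le a$ be gauges and let $V$ be an $(M,d)$-net. Let $h$ be $M$-bi-Lipschitz and smooth in $\Omega_d$, with $\norm{Dh}_d\le M$. Suppose $Q_s\colon\C\to\C$ is a homotopy with $Q_0=\id$, $Q_1=h$, and $\abs{Q_s-\id}\le Ma$ on $V$. Suppose also that for all $p\in V$ and $y\in\C$,
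\begin{equation}\label{Qcond}
\begin{gathered}
\abs{Q_s(y)-Q_s(p)}\ge\abs{y-p}/M,\\
\abs{(Q_s-Q_{s'})(y)-(Q_s-Q_{s'})(p)}\le M\abs{s-s'}\abs{y-p}.
\end{gathered}
\end{equation}
Then there is a $C(M)$-isotopy $\psi_s$, $0\le s\le1$, between $a$ and $d$, with $\psi_1=h$.
\end{proposition}

\begin{proof}
\textbf{Step 1.} \emph{Extension from $V$.} Divide $[0,1]$ into $C$ short intervals $[s_i,s_{i+1}]$. Let $\mathbf E_i$ be Whitney's linear extension operator for the closed set $Q_{s_i}(V)$. It increases Lipschitz constants by at most an absolute factor. Set $H_0=\id$ and
\[
H_s=\Big(\id+\mathbf E_i\big[(Q_s-Q_{s_i})\circ(Q_{s_i}|_V)^{-1}\big]\Big)\circ H_{s_i},\qquad s_i\le s\le s_{i+1}.
\]
The perturbation of the identity is $\frac12$-Lipschitz if the intervals are short enough. So $H_s$ is $C$-bi-Lipschitz, $H_s=Q_s$ on $V$, and $\Lip(H_s-H_{s'})\le C\abs{s-s'}$. By (N2), $\abs{H_s-\id}\le Ca$.

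\textbf{Step 2.} \emph{We have $\PP H_1=\PP h$.} Let $y\notin V$, let $p\in V$ be nearest to $y$, and put $z_s=H_s^{-1}(Q_s(y))$. By~\eqref{Qcond}, both $\dist(z_s,V)$ and $\abs{z_s-p}$ are comparable to $\abs{y-p}$. Moreover,
\[
\abs{z_s-z_{s'}}\le C\abs{(Q_s-Q_{s'})(y)-(H_s-H_{s'})(z_{s'})}\le C\abs{s-s'}\abs{y-p},
\]
as one sees by subtracting the common value of the two differences at $p$. The hyperbolic density of $\C\setminus V$ is at most $2/\dist(\cdot,V)$, so the paths $z_s$ have uniformly bounded hyperbolic length. Hence $H_1^{-1}\circ h$ preserves each component of $\C\setminus V$ and has a lift at bounded distance from the identity. This lift is the identity on $\partial\D$, which proves the claim.

\textbf{Step 3.} \emph{A quasiconformal isotopy.} As in~\cite{EM}, let $w_s$ be a quasiconformal mapping with Beltrami coefficient $s\mu_h$, where $w_0=\id$ and $w_1=h$. Define
\[
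\Psi_s=\PP H_s\circ(\PP w_s)^{-1}\circ w_s=H_s\circ\Theta_s,\qquad\Theta_s=\theta_{H_s}\circ\theta_{w_s}^{-1}.
\]
Then $\Psi_0=\id$, and $\Psi_1=h$ by Step 2. Since $\abs{D\mu_h}\le C/d$, the rescaled limits of $w_s$ have constant Beltrami coefficients. So the mappings $w_s$ are asymptotically affine. By Lemma~\ref{affine} and the remark preceding it, the same is true of $\theta_{w_s}^{-1}$, and then of $\Psi_s$.

Lemma~\ref{cont} and~\eqref{fixV} give $\abs{\Theta_s-\Theta_{s'}}\le o(1)d$ as $\abs{s-s'}\to0$. Since $\abs{\Theta_{s'}-\id}\le Cd$, it follows that
\begin{equation}\label{equi}
\abs{(\Psi_s-\Psi_{s'})-(H_s-H_{s'})}\le o(1)\,d .
\end{equation}

\textbf{Step 4.} \emph{Smoothing.} By~\eqref{moll} and Taylor's formula, $\Lip(\Sm^t_dh-h)\le Ct$. Fix $t=t(M)$ so that this is at most $1/(2M)$ and Lemma~\ref{smooth} applies to all $\Psi_s$. The mappings $u_s=\Sm_d^t\Psi_s$ are then $C_1$-bi-Lipschitz, with $\abs{u_s-\id}\le C_1a$ and $\norm{Du_s}_d\le C_1$ for each fixed $s$. By~\eqref{equi} there is $n=n(M)$ such that $\Lip(u_s-u_{s'})\le1/(2C_1)$ whenever $\abs{s-s'}\le1/n$. The required isotopy is the piecewise linear path through
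\[
\id=u_0,\ u_{1/n},\ \dots,\ u_1=\Sm^t_dh,\ h.\qedhere
\]
\end{proof}

\section{Refinement of an approximant}\label{secref}

The next proposition passes to a finer scale. Part (ii) says that the new scale vanishes on a definite portion of any nearly straight curve along which $f$ is nearly linear, provided the directions are the prescribed ones.

\begin{proposition}\label{refine}
There is $\epsilon_0=\epsilon_0(L)\in(0,1)$ with the following property. Let $r$ be an $\epsilon_0$-Lipschitz gauge, $g$ an approximant at scale $r$, and $e,v$ unit complex numbers. Then there are an $\epsilon_0$-Lipschitz gauge $r'\le r/2$ and an approximant $g'$ at scale $r'$ such that:
\begin{enumerate}[\rm(i)]
\item There is a $C(L)$-isotopy $\psi_s$, $0\le s\le1$, between $r$ and $r'$, with $\psi_1=g^{-1}\circ g'$.
\item For every $\Lambda\ge1$ the following holds with some $\delta=\delta(L,\Lambda)>0$. Let $\gamma\colon\R\to\C$ be $\Lambda$-bi-Lipschitz and put $\Gamma=(\gamma,f\circ\gamma)$. Let $m=(m_1,m_2)$ be a difference quotient of $\Gamma$ such that
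\begin{equation}\label{type}
\Big|\frac{m_1}{\abs{m_1}}-e\Big|+\Big|\frac{m_2}{\abs{m_2}}-v\Big|\le\delta .
\end{equation}
Call $\tau\in\R$ \emph{flat} if $x=\gamma(\tau)$ lies in $\Omega_r$ and
\begin{equation}\label{flat}
\abs{\Gamma(\tau+u)-\Gamma(\tau)-mu}\le\delta\big(\abs u+r'(x)\big)\qquad\text{for }\abs u\le r(x)/\delta .
\end{equation}
If $\tau$ is flat, then $[\tau-r(x)/\delta,\tau+r(x)/\delta]$ contains an interval $J'$ of length $\delta r(x)$ such that $r'(\gamma(\tau'))=0$ for every flat $\tau'\in J'$.
\end{enumerate}
\end{proposition}

The following lemma expresses the fact that a line separates the plane.

\begin{lemma}\label{line}
For every $L_2\ge1$ there is $\delta_0\in(0,1)$ with this property. Let $h$ be $L_2$-bi-Lipschitz with $h(0)=0$. Suppose that for some $\mu>0$ we have $\abs{h(w)-\mu w}\le\delta_0$ for all real $w$ with $\abs w\le1/\delta_0$. Then
\[
\dist\big(h(y)/y,\,(-\infty,0]\big)\ge\delta_0\qquad\text{for }\abs y=1 .
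\]
\end{lemma}

\begin{proof}
Otherwise, a limit of counterexamples satisfies $h(w)=\mu w$ on $\R$ with $\mu>0$, while $h(y)/y\le0$ for some $y$. This is impossible, since $h$ preserves each of the two half-planes.
\end{proof}

\subsection{Proof of Proposition~\ref{refine}}
Put $L_2=L_1^2$ and take $\delta_0$ from Lemma~\ref{line}. There is $M_1\ge2$ such that
\begin{equation}\label{M1}
M_1^{-1}\le\abs{1-s+sq}\le M_1\quad\text{if }0\le s\le1,\ \abs q\le L_2,\ \dist(q,(-\infty,0])\ge\delta_0/2 .
\end{equation}
Set
\[
M_0=L_2^2M_1,\qquad R=1000M_0^2,\qquad\lambda=10^{-3}/R .
\]
Next we choose a small $\eta>0$, put $S=10^5R^4/\eta$, and finally choose a small $\epsilon_0$. All of these depend only on $L$. In particular, we require that $r$ vary by less than one percent on each disk $B(x,100Sr(x))$.

\medskip
\textbf{Step 1.} \emph{The centers.} We construct a set $\mathcal C\subset\Omega_r$ such that
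\begin{gather}
\abs{c-c'}\ge R^2\max(r(c),r(c'))\qquad\text{for distinct }c,c'\in\mathcal C,\label{sep}\\
\dist\big(\mathcal C,\ x+[-Sr(x),Sr(x)]\,e\big)\le\eta r(x)/10\qquad\text{for }x\in\Omega_r.\label{forest}
\end{gather}
In this step we may assume $e=1$. Let $S_0=S/10$. Let $T_c$ be the rectangle centered at $c$ with horizontal half-side $4S_0r(c)$ and vertical half-side $\eta r(c)/50$. Take a maximal set $\mathcal C$ that satisfies~\eqref{sep} and has disjoint rectangles $T_c$.

Fix $x\in\Omega_r$ and consider the centers within $2R^2r(x)$ of the segment $x+[-S_0r(x),S_0r(x)]$. Their rectangles cut disjoint intervals from the vertical segment of length $6R^2r(x)$ centered at $x$. So there are at most $300R^2/\eta$ of them. Each excludes, through~\eqref{sep}, a part of the horizontal segment of length at most $4R^2r(x)$. Hence some point $x'$ of that segment is not excluded. By maximality $T_{x'}$ meets some $T_c$, and this $c$ verifies~\eqref{forest}.

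\medskip
\textbf{Step 2.} \emph{The new scale.} Let $h=g^{-1}\circ f$. For $c\in\mathcal C$ define
\[
D_c=B(c,\eta r(c)),\qquad A_c=D(g^{-1})(f(c)),\qquad\zeta_c=\frac{A_cv}{e\,\abs{A_cv}} .
\]
A pair $(p,y)$ with $p\in D_c$ and $0<\abs{y-p}<2R\eta r(c)$ is a \emph{reversed chord} if
\[
\dist\Big(\bar\zeta_c\,\frac{h(y)-h(p)}{y-p},\ (-\infty,0]\Big)<\delta_0 .
\]
Let $\sigma(p)$ be the supremum of the lengths of reversed chords issuing from $p$. Here and below $\sup\varnothing=0$. The function $\sigma$ is lower semicontinuous on $D_c$.

A radius $t>0$ is \emph{anchored at $x$} if $B(x,t)$ contains points $p,q\in\bigcup D_c$ with
\[
\abs{p-q}\ge t/4,\qquad\sigma(p),\ \sigma(q)\le10^{-3}\lambda t .
\]
Let $d_0(x)$ be the supremum of the radii $t\le\eta r(x)/10$ that are not anchored at $x$. Define
\[
d(x)=\inf_{y\in\C}\big(d_0(y)+\abs{x-y}\big),\qquad r'=\epsilon_0d,\qquad E=\{d=0\}.
\]
Then $d$ is a gauge and $d\le d_0\le\eta r/10$. Let $g'$ be an approximant at scale $r'$, and put $h'=g^{-1}\circ g'$. Both $h$ and $h'$ are $L_2$-bi-Lipschitz, and
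\begin{equation}\label{hh}
\abs{h'-h}\le L_1\epsilon_0d,\qquad\abs{h'-\id}\le2L_1r .
\end{equation}

\medskip
\textbf{Step 3.} \emph{The net.} Let $G=\{p\in\bigcup D_c\colon\sigma(p)<\lambda d(p)\}$. Let $V_0$ be the union of $E$ and a maximal subset of $G$ whose points satisfy $\abs{p-q}\ge10^{-3}\max(d(p),d(q))$. We claim that
\begin{equation}\label{two}
\begin{gathered}
\text{if $0<d(x)\le\eta r(x)/100$, then $B(x,4d(x))$ contains}\\
\text{two points of $V_0$ at distance at least $d(x)/4$.}
\end{gathered}
\end{equation}
Choose $y$ with $d_0(y)+\abs{x-y}<\frac32d(x)$. The radius $\frac32d(x)$ is anchored at $y$. So $B(x,3d(x))$ contains points $p,q$ with $\abs{p-q}\ge\frac38d(x)$, each of which either belongs to $G$ or has $d\le0.002\,d(x)$. If $p\notin G\cup E$, repeat this argument with $p$ in place of $x$, and continue. The process either stops in $G\cup E$ or converges to a point of $E$. Thus $p$ and $q$ are within $0.01\,d(x)$ of $G\cup E$. By maximality they are within $0.02\,d(x)$ of $V_0$. This proves~\eqref{two}.

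If $x\in E\cap\Omega_r$, there are arbitrarily small radii anchored at points arbitrarily close to $x$. So $x$ lies in some $D_c$, and $\sigma(x)=0$. In particular, $V_0\cap\Omega_r\subset\bigcup D_c$.

Call a center $c$ \emph{idle} if $D_c$ misses $V_0$. By~\eqref{two}, an idle center satisfies $d(c)>\eta r(c)/100$. Let $V$ be the union of $V_0$ and the idle centers. It is closed and satisfies (N1). It satisfies (N2) by~\eqref{two} when $d(x)\le\eta r(x)/100$. For the other points $x$, it does so because $B(x,10Sr(x))$ contains two of the disks $D_c$, by~\eqref{forest}. Hence $V$ is a $(C,d)$-net.

Write $q(p,y)=(h'(y)-h'(p))/(y-p)$. Suppose that
\[
p\in V_0\cap D_c,\qquad y\ne p,\qquad\lambda d(p)\le\abs{y-p}<2R\eta r(c).
\]
Then the chord $(p,y)$ is not reversed. By~\eqref{hh}, passing from $h$ to $h'$ changes its difference quotient by at most $3L_1\epsilon_0/\lambda$. For small $\epsilon_0$ we therefore have
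\begin{equation}\label{good}
\dist\big(\bar\zeta_c\,q(p,y),\,(-\infty,0]\big)\ge\delta_0/2 .
\end{equation}

\medskip
\textbf{Step 4.} \emph{The homotopy.} We first describe how to \emph{fill} an annulus or punctured disk $A$ centered at $p$. Since $h'$ preserves orientation, $\log q(p,\cdot)$ has continuous branches on $\C\setminus\{p\}$. Let $\ell$ be one of them. Suppose that $Q_s(p)$ is given, and that on the boundary circles of $A$
\begin{equation}\label{fill}
Q_s(y)=Q_s(p)+(y-p)\,e^{\ell_s(y)},\qquad\ell_0=0,\quad\ell_1=\ell .
\end{equation}
Extend $\ell_s-s\ell$ to $A$ affinely along radii, or as a constant along radii if $A$ is a punctured disk. Then define $Q_s$ in $A$ by~\eqref{fill}. If $\abs{\re\ell_s}\le\log M_1$ on the boundary circles, then $\abs{\re\ell_s}\le\log M_0$ in $A$. The bound on $\abs{\partial_s\ell_s}$ increases by at most $2\sup_A\abs\ell$.

For each center $c$ choose $o=o_c\in V\cap D_c$. We use three kinds of disks:
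\begin{itemize}
\item the \emph{large disk} $B(o,Rr(c))$;
\item if $c$ is not idle, the \emph{middle disk} $B(o,R\eta r(c))$;
\item the \emph{small disks} $B(p,\lambda d(p))$, where $p\in V_0\cap D_c\cap\Omega_d$.
\end{itemize}
The large disks are disjoint. The small disks are disjoint and lie inside the middle disk.

Outside the interiors of the large disks, and at the points $o_c$, put $Q_s=(1-s)\id+sh'$. On the boundary of a large disk, $\abs{q(o,y)-1}\le\frac12$ by~\eqref{hh}. So~\eqref{fill} holds there, with $p=o$ and $\ell_s=\Log(1-s+sq)$, where $\Log$ is the principal branch. This determines a branch $\ell$. If $c$ is idle, we fill the punctured large disk.

Suppose $c$ is not idle. By~\eqref{good}, on the boundary of the middle disk we have $\ell=i\vartheta+\Log(\bar\zeta_cq(o,\cdot))$ for a constant $\vartheta$ with $e^{i\vartheta}=\zeta_c$. In the middle disk, with the punctured interiors of the small disks removed, put
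\begin{equation}\label{inner}
Q_s(y)=Q_s(o)+e^{is\vartheta}\big[(1-s)(y-o)+s\bar\zeta_c\,(h'(y)-h'(o))\big].
\end{equation}
For such $y$ and for $p\in V\cap D_c$ this gives
\begin{equation}\label{innerdiff}
Q_s(y)-Q_s(p)=(y-p)\,e^{is\vartheta}\big(1-s+s\bar\zeta_c\,q(p,y)\big).
\end{equation}
Thus~\eqref{fill} holds on the boundaries of the middle and small disks, about their respective centers, with $\ell_s=is\vartheta+\Log(1-s+s\bar\zeta_cq)$. We fill the annulus between the middle and large disks, and we fill each punctured small disk.

All the branches $\ell$ are bounded by $C(L)$ in the regions where they are used, and so is $\vartheta$. Indeed, the gradient of $\log q(p,\cdot)$ is at most $C/\abs{y-p}$. If $r'(p)>0$, it is also at most $C/r'(p)$ in $B(p,r'(p)/2)$, by~\eqref{quot}. The annulus has ratio of radii $1/\eta$, and each punctured disk has radius at most $Cr'(p)$.

\medskip
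\textbf{Step 5.} \emph{Proof of \textup{(i)}.} Say that a pair $(p,y)$ is \emph{$N$-controlled} if for all $s$
\[
N^{-1}\le\frac{\abs{Q_s(y)-Q_s(p)}}{\abs{y-p}}\le N,\qquad\abs{\partial_s(Q_s(y)-Q_s(p))}\le C(L)\abs{y-p}.
\]
By the choice of $R$, the triangle inequality gives the following rule. If $(p,p')$ and $(p',y)$ are $N$-controlled with $N\le4M_0$, and one of these pairs is at least $R/4$ times as long as the other, then $(p,y)$ is $4N$-controlled.

First let $p\in V\cap D_c$, and let $y$ lie in the large disk of $c$. If $Q_s(y)$ is given by~\eqref{inner}, then $(p,y)$ is $M_0$-controlled by~\eqref{M1}, \eqref{good} and~\eqref{innerdiff}. Otherwise $y$ lies in a filled region with center $p'$, and $(p',y)$ is $M_0$-controlled. If $p\ne p'$, the rule applies: $\abs{p-p'}\ge R\abs{y-p'}$ for a small disk, while $\abs{y-p'}\ge\frac R2\abs{p-p'}$ for the annulus. In all cases $(p,y)$ is $4M_0$-controlled.

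It follows that, for small $\eta$, we have $\abs{Q_s-\id}\le3L_1r$ and $\abs{\partial_sQ_s}\le Cr$ on $V$. The same estimates hold outside the large disks. If $p\in V$ and $y$ is outside the large disks, then $\abs{y-p}\ge\frac R4\max(r(p),r(y))$, so $(p,y)$ is $2$-controlled. For the same reason $(p,o_c)$ is $2$-controlled when $p\in V\setminus D_c$. In this case $\abs{p-o_c}\ge\frac12R^2r(c)$, so the rule controls $(p,y)$ for every $y$ in the large disk of $c$.

We have verified~\eqref{Qcond}. The regions used in the construction accumulate only at points of $V$, where the estimates show that $Q$ is continuous. Finally, $\norm{Dh'}_d\le C$ by~\eqref{quot}. Proposition~\ref{isotopy} gives a $C(L)$-isotopy between $r$ and $d$, and hence between $r$ and $r'$.

\medskip
\textbf{Step 6.} \emph{Proof of \textup{(ii)}.} In this step $C'$ denotes constants depending on $L$ and $\Lambda$. Note that $\Lambda^{-1}\le\abs{m_1}\le\Lambda$ and $L^{-1}\le\abs{m_2/m_1}\le L$.

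Let $\tau$ be flat and $x=\gamma(\tau)$. By~\eqref{forest} there are a center $c$ and a real $w$ with $\abs w\le Sr(x)$ such that $\abs{x+we-c}\le\eta r(x)/10$. By~\eqref{type} and~\eqref{flat}, the point $\gamma(\tau+w/\abs{m_1})$ is within $C'\delta r(x)$ of $x+we$. Let $J'$ be the interval of length $\delta r(x)$ centered at $\tau+w/\abs{m_1}$. For small $\delta$ it lies in the required range, and $\gamma(J')\subset B(c,\eta r(c)/2)$.

Let $\tau'\in J'$ be flat, put $x'=\gamma(\tau')$, and suppose that $d(x')>0$. We show that every radius $t$ with $d(x')/2\le t\le\eta r(x')/10$ is anchored at $x'$. This gives $d_0(x')\le d(x')/2$, which contradicts $d\le d_0$.

The disk $B(x',t)$ lies in $D_c$ and contains two points of the curve at distance $t/2$. So it suffices to prove $\sigma(p)\le10^{-3}\lambda t$ for every point $p=\gamma(\tau'')$ of this disk. Consider a chord $(p,y)$ of length $\varrho$, where $10^{-3}\lambda t\le\varrho<2R\eta r(c)$. Both $\abs{\tau''-\tau'}$ and $r'(x')$ are at most $C'\varrho$. For real $w$ with $\abs w\le\varrho/\delta_0$, compare $p+we$ with $\gamma(\tau''+w/\abs{m_1})$. Using~\eqref{type} and~\eqref{flat} at $\tau'$, we obtain
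\[
\big|f(p+we)-f(p)-w\abs{m_2/m_1}\,v\big|\le C'\delta\varrho .
\]
The points involved lie within $C(L)\eta r(c)$ of $f(c)$, and there $\abs{D(g^{-1})-A_c}\le C(L)\eta$. These two constants do not depend on $\eta$. Hence, with $\mu=\abs{m_2/m_1}\abs{A_cv}$,
\[
\abs{h(p+we)-h(p)-\mu w\zeta_ce}\le\big(C'\delta+C(L)\eta\big)\varrho\le\delta_0\varrho,
\]
provided $\eta=\eta(L)$ and then $\delta=\delta(L,\Lambda)$ are small. Lemma~\ref{line}, applied to
\[
z\mapsto\bar\zeta_c\,\bar e\,\big(h(p+\varrho ez)-h(p)\big)/\varrho,
\]
shows that $(p,y)$ is not reversed. This completes the proof.\qed

\section{Thinness of the unfinished set}\label{secthin}

Let $r_0$ be a positive constant and $g_0$ an approximant at scale $r_0$. We obtain $r_{k+1}$ and $g_{k+1}$ from $r_k$ and $g_k$ by Proposition~\ref{refine}, with the directions
\[
(e_k,v_k)=\big(\exp(2\pi ik\sqrt2),\ \exp(2\pi ik\sqrt3)\big).
\]
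By Kronecker's theorem, every sufficiently long run of consecutive pairs is as dense in the torus as we wish. No constant below depends on $r_0$.

\begin{proposition}\label{curves}
Given $\Lambda\ge1$ and $\kappa>0$, the following holds for all $K\ge K_0(L,\Lambda,\kappa)$ and all $k$. Let $\gamma\colon\R\to\C$ be $\Lambda$-bi-Lipschitz, and let $J_0$ be a compact interval with $\min_{J_0}r_k\circ\gamma\le\abs{J_0}$. Then
\[
\abs{\{\tau\in J_0\colon r_{k+K}(\gamma(\tau))>0\}}\le\kappa\abs{J_0}.
\]
\end{proposition}

\begin{proof}
Constants in this proof depend on $L$ and $\Lambda$. Let $\Gamma$ and $\delta$ be as in Proposition~\ref{refine}(ii), and put $\varrho_l=r_l\circ\gamma$. For $l\ge k$ let $\mathcal W_l$ be the family of maximal dyadic subintervals $J$ of $J_0$ with $\abs J\le\min_J\varrho_l$. They cover $J_0\cap\{\varrho_l>0\}$, and $\varrho_l\le4\Lambda\abs J$ on $J$.

Let $\Gamma_l$ be obtained from $\Gamma|_{J_0}$ by linear interpolation on each $J\in\mathcal W_l$. Then $\abs{\Gamma_l-\Gamma}\le C\varrho_l$. The families $\mathcal W_l$ are nested, so the derivatives $\Gamma_l'$ form a bounded martingale, and its increments are orthogonal.

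We fix a small $\beta>0$, then a large integer $n$, and then take $K$ large. By orthogonality and the pigeonhole principle, there is $l$ with $k\le l\le k+K-3n$ such that
\[
\int_{J_0}\abs{\Gamma'_{l+3n}-\Gamma'_l}^2+\abs{J_0\cap\{\varrho_l>0=\varrho_{l+3n}\}}\le\frac{Cn}K\abs{J_0}.
\]
Let $\mathcal M$ be the uncentered maximal operator on $J_0$. Let $Z\subset J_0$ be the union of three sets:
\begin{itemize}
\item the set where $\varrho_l>0=\varrho_{l+3n}$;
\item the set where $\mathcal M(\Gamma'_{l+3n}-\Gamma_l')>\delta/2$;
\item the points of each $J\in\mathcal W_l$ within $\beta\abs J$ of its endpoints.
\end{itemize}
The maximal theorem gives $\abs Z\le(2\beta+Cn/K)\abs{J_0}$.

Let $J\in\mathcal W_l$, and let $m$ be the value of $\Gamma'_l$ on $J$. If $n$ is large, there is $j$ with $l+n\le j<l+2n$ for which $(e_j,v_j)$ satisfies~\eqref{type}. We claim that every $\tau\in J\setminus Z$ is flat for the step from $r_j$ to $r_{j+1}$. First, $\varrho_j(\tau)>0$, and
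\[
\varrho_j(\tau)/\delta\le4\Lambda2^{-n}\abs J/\delta\le\beta\abs J .
\]
So $\tau+u\in J$ whenever $\abs u\le\varrho_j(\tau)/\delta$. For such $u$,
\begin{align*}
\abs{\Gamma(\tau+u)-\Gamma(\tau)-mu}&\le\tfrac\delta2\abs u+C\big(\varrho_{l+3n}(\tau)+\varrho_{l+3n}(\tau+u)\big)\\
&\le\tfrac\delta2\abs u+C2^{-n}\big(2\varrho_{j+1}(\tau)+\Lambda\abs u\big).
\end{align*}
This gives~\eqref{flat} when $n$ is large.

Let $\tau\in J\setminus Z$, and let $J'\subset J$ be the interval from Proposition~\ref{refine}(ii). A point of $J'\setminus Z$ would be flat. Then $\varrho_{j+1}$ would vanish there, and the point would belong to $Z$ after all. Thus $J'\subset Z$, and $\mathcal M\mathbf 1_Z(\tau)\ge\delta^2/2$. By the maximal theorem again,
\[
\abs{J_0\cap\{\varrho_l>0\}}\le C\abs Z\le C(\beta+n/K)\abs{J_0}\le\kappa\abs{J_0}.\qedhere
\]
\end{proof}

\begin{definition}
A gauge $a$ is \emph{$\kappa$-thin} in a gauge $b$ if $a\le\kappa b$ and there is a Lipschitz mapping $\omega\colon\R^2\to\R^2$ such that
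\[
\abs\omega\le\kappa b,\qquad\abs{D\omega-\chi}\le\kappa\quad\text{a.e.}
\]
Here $\chi(x)$ is a diagonal matrix with entries in $[0,1]$, and $\chi=I$ in $\Omega_a$.
\end{definition}

\begin{corollary}\label{thin}
Given $M\ge1$ and $\kappa>0$, the following holds for all $K\ge K_1(L,M,\kappa)$ and all $k$. If $F$ is $M$-bi-Lipschitz and $\abs{F-\id}\le Mr_k$, then $a=M^{-1}r_{k+K}\circ F^{-1}$ is $\kappa$-thin in $b=r_k$.
\end{corollary}

\begin{proof}
By~\eqref{compar}, $a\le C2^{-K}b$. Let $\varphi_i$ be the partition of unity~\eqref{partition} for $b$. Let $W_i$ be the intersection of $\Omega_a$ with the open disk of radius $b(x_i)/10$ about $x_i$. Fix a small $\kappa'>0$.

If $\phi\colon\R\to\R$ is $1/\kappa'$-Lipschitz, then $\tau\mapsto F^{-1}(\tau+i\phi(\tau))$ is bi-Lipschitz. Apply Proposition~\ref{curves} to this curve on an interval of length $C(M)b(x_i)$. For large $K$ we get
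\[
\abs{\{\tau\colon\tau+i\phi(\tau)\in W_i\}}\le\kappa'b(x_i).
\]
Following~\cite{ACP}, define the width function
\[
w_i(z)=\sup\Big(\abs{\{\tau\le t\colon\tau+i\phi(\tau)\in W_i\}}-(t-\re z)\Big).
\]
The supremum is taken over $t\ge\re z$ and over $1/\kappa'$-Lipschitz functions $\phi$ with $\phi(t)=\im z$. Then $0\le w_i\le\kappa'b(x_i)$.

Let $u>0$. Every competitor for $z+u$ is a competitor for $z$, so $w_i(z+u)\le w_i(z)+u$. Prolonging competitors horizontally shows that $w_i(z+u)\ge w_i(z)$, and that $w_i(z+u)=w_i(z)+u$ if $[z,z+u]\subset W_i$. Prolonging them with slope $\pm1/\kappa'$ shows that $\abs{w_i(z+iu)-w_i(z)}\le\kappa'u$. Thus
\[
0\le\partial_1w_i\le1,\qquad\abs{\partial_2w_i}\le\kappa',\qquad\partial_1w_i=1\ \text{ in }W_i .
\]
Interchange the coordinates to obtain $\hat w_i$, and set
\[
\omega=\sum_i\varphi_i\,(w_i,\hat w_i),\qquad\chi=\sum_i\varphi_i\operatorname{diag}(\partial_1w_i,\partial_2\hat w_i).
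\]
Then $\abs\omega\le C\kappa'b$ and $\abs{D\omega-\chi}\le C\kappa'$, with an absolute constant $C$.
\end{proof}

\section{Resetting the metric, proof of Theorem~\ref{main}}\label{secreset}

In this section we omit the sign of composition. We say that a continuous path of homeomorphisms has \emph{length at most $C$} if it satisfies~\eqref{length} after reparametrization.

The first lemma shows that on a thin set one can prescribe the metric tensor almost exactly.

\begin{lemma}\label{reset}
Let $X$ and $G$ be symmetric matrix fields on $\Omega_b\times[0,T]$, with $X,G\ge I/N$ and $\norm X_b,\norm G_b\le N$. Let $a$ be $\kappa$-thin in $b$, where $\kappa\le\kappa_0(N)$. Then there is a $C$-family $\rho_s$ between $b$ and $a$ such that
\[
\norm{\rho^*X-G}_a\le C\kappa,\qquad C=C(N).
\]
We have $\rho_s=\id$ whenever $X(\cdot,s)=G(\cdot,s)$. For each fixed $s$, the mappings $(1-t)\id+t\rho_s$, $0\le t\le1$, form a $C$-isotopy between $b$ and $a$.
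\end{lemma}

\begin{proof}
Let $U$ be the positive definite solution of $UXU=G$. It is a smooth function of $X$ and $G$, and equals $I$ when $X=G$. Thus $U\ge I/C$ and $\norm U_b\le C$. Put
\[
\zeta=(U-I)\,\omega,\qquad\xi=\Sm^1_a\zeta,\qquad\rho=\id+\xi,
\]
with $\zeta=0$ outside $\Omega_b$. Then $\abs\xi+\abs{\partial_s\xi}\le C\kappa b$. Almost everywhere in $\Omega_b$,
\begin{equation}\label{Dzeta}
D\zeta=(U-I)\chi+O(\kappa),\qquad\partial_sD\zeta=(\partial_sU)\chi+O(\kappa).
\end{equation}

Let $x\in\Omega_a$. On $B(x,a(x)/2)$ we have $\chi=I$, and both $U$ and $\partial_sU$ vary there by $O(\kappa)$, because $a\le\kappa b$. So $y\mapsto\zeta(y)-(U(x)-I)y$ and its $s$-derivative are $C\kappa$-Lipschitz on this disk. Now~\eqref{moll} gives
\begin{equation}\label{DrhoU}
\norm{D\rho-U}_a\le C\kappa .
\end{equation}
Also $\norm{X\circ\rho-X}_a\le C\kappa$. For the terms of this norm without $x$-derivatives we use the bound on $\xi$ and $\partial_s\xi$. The other terms carry a factor $a/b\le\kappa$. Since $G=UXU$, the estimate for $\rho^*X-G$ follows.

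It remains to bound the Jacobian below. In $\Omega_a$ this is done by~\eqref{DrhoU}. Almost everywhere in $\Omega_b\setminus\Omega_a$ we have $D\xi=D\zeta$ by (F1). If $\chi=\operatorname{diag}(\chi_1,\chi_2)$, then
\begin{align*}
\det\big(I+(U-I)\chi\big)={}&(1-\chi_1)(1-\chi_2)+\chi_1(1-\chi_2)U_{11}\\
&+(1-\chi_1)\chi_2U_{22}+\chi_1\chi_2\det U\ \ge\ 1/C .
\end{align*}
For small $\kappa$, \eqref{Dzeta} and (F2) show that $\rho_s$ is $C$-bi-Lipschitz. The same argument applies to $\id+t\xi$, with $(1-t)I+tU$ in place of $U$.
\end{proof}

We can now run arbitrarily many isotopies at once. The constants in the next lemma depend neither on $n$ nor on $T$.

\begin{lemma}\label{round}
For every $M\ge1$ there are $\kappa(M)>0$ and $M'\ge M$ with the following property. Let $T\ge1$, and let $a_1\ge b_1\ge a_2\ge\dots\ge b_n\ge a_{n+1}$ be gauges. Suppose that for $j=1,\dots,n$:
\begin{enumerate}[\rm(a)]
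\item $A_{j,s}$, $0\le s\le T$, is an $M$-isotopy between $a_j$ and $b_j$, and $B_j$ is an $M$-map between $b_j$ and $a_{j+1}$;
\item $F_j=A_{1,T}B_1\cdots A_{j-1,T}B_{j-1}A_{j,T}$ is $M$-bi-Lipschitz, and $\norm{F_j^*I}_{b_j}\le M$;
\item $\hat a_j=M^{-1}a_{j+1}\circ B_j^{-1}$ is $\kappa(M)$-thin in $b_j$.
\end{enumerate}
Then there are homeomorphisms $\rho_1,\dots,\rho_n$ such that, with $F_j'=\rho_1B_1\cdots\rho_jB_j$:
\begin{enumerate}[\rm(i)]
\item $F_nB_n$ is joined to $F_n'$ by a path of length at most $M'T$;
\item $((1-t)\id+t\rho_j)B_j$, $0\le t\le1$, is an $M'$-family between $b_j$ and $a_{j+1}$;
\item $F_j'$ is $M'$-bi-Lipschitz, and $\norm{(F_j')^*I}_{a_{j+1}}\le M'$;
\item if every $B_j$ is the identity, then so is every $\rho_j$.
\end{enumerate}
\end{lemma}

\begin{proof}
Starting from $\Phi_{0,s}=\id$, we construct families $\rho_{j,s}$ and put
\[
\Phi_{j,s}=\Phi_{j-1,s}\,A_{j,s}\,\rho_{j,s}\,B_j .
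\]
We shall maintain the estimates
\begin{equation}\label{induct}
\norm{\Phi_j^*I}_{a_{j+1}}\le N,\qquad\Phi_j^*I\ge I/N\ \text{ in }\Omega_{a_{j+1}}.
\end{equation}
To specify $N$, consider
\[
G_j=(1-s/T)\,I+(s/T)\,F_j^*I .
\]
By (b), $G_j\ge I/M^2$ and $\norm{G_j}_{b_j}\le C(M)$. Choose $N=N(M)$ so that $B_j^*Y$ satisfies the bounds in~\eqref{induct} for every symmetric field $Y$ with
\begin{equation}\label{target}
\norm{Y-G_j}_{\hat a_j}\le1/(2M^2).
\end{equation}
This is possible by the chain rule, since $\hat a_j\circ B_j=a_{j+1}/M$.

Suppose~\eqref{induct} holds for $j-1$. By Lemma~\ref{pullback}, the fields $X_j=A_j^*\Phi_{j-1}^*I$ and $G_j$ satisfy the hypotheses of Lemma~\ref{reset} on $\Omega_{b_j}$, with a constant depending only on $M$. Let $\rho_{j,s}$ be the family given by that lemma. If $\kappa(M)$ is small, the pullback of $X_j$ by this family satisfies~\eqref{target}. This proves~\eqref{induct} for $j$, with the same $N$.

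By induction, $X_j=G_j$ at $s=T$, so $\rho_{j,T}=\id$ and $\Phi_{n,T}=F_nB_n$. Put $\rho_j=\rho_{j,0}$. Then $\Phi_{j,0}=F_j'$. If all $B_j$ are the identity, the same induction at $s=0$ proves (iv). Statement (ii) follows from Lemma~\ref{reset}.

We now estimate the metric tensor of $\Phi_{n,s}$ in the whole plane. Where one of the gauges vanishes, all subsequent factors are the identity. Therefore
\[
\Phi_{n,s}=
\begin{cases}
\id&\text{in }\C\setminus\Omega_{a_1},\\
\Phi_{j-1,s}A_{j,s}&\text{in }\Omega_{a_j}\setminus\Omega_{b_j},\\
\Phi_{j-1,s}A_{j,s}\rho_{j,s}B_j&\text{in }\Omega_{b_j}\setminus\Omega_{a_{j+1}}.
\end{cases}
\]
For $j=n$ the last formula holds in all of $\Omega_{b_n}$. On each of these sets we use (F1), the estimate~\eqref{induct} for $j-1$, and Lemma~\ref{pullback}. The fixed mapping $B_j$ changes the bounds by at most a factor $M^2$. We obtain, for all $s,s'$ and a.e.\ in $\C$,
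\[
I/C\le\Phi_{n,s}^*I\le CI,\qquad\abs{\Phi_{n,s}^*I-\Phi_{n,s'}^*I}\le C\abs{s-s'},\qquad C=C(M).
\]
Hence the singular values of $D(\Phi_{n,s}\Phi_{n,s'}^{-1})$ lie between $e^{-M'\abs{s-s'}}$ and $e^{M'\abs{s-s'}}$ a.e. This proves (i). The same estimate with $j$ in place of $n$, together with~\eqref{induct}, proves (iii).
\end{proof}

\begin{proof}[Proof of Theorem~\ref{main}]
\textbf{Step 1.} \emph{Blocks.} Let $\psi_{k,s}$ be the isotopy from Proposition~\ref{refine}(i) that ends at $g_k^{-1}g_{k+1}$. Given $k$ and $K$, concatenate the families
\[
g_k^{-1}g_{k+i}\,\psi_{k+i,s},\qquad0\le s\le1,\quad i=0,\dots,K-1 .
\]
The result is an $M$-isotopy between $r_k$ and $r_{k+K}$, defined on $[0,K]$ and ending at $g_k^{-1}g_{k+K}$. This follows from~\eqref{compar}, \eqref{quot} and the chain rule in $\Omega_{r_{k+i}}$. Outside that set the $i$th family does not depend on $s$. The constant $M=M(L)$ is independent of $K$, because~\eqref{quot} holds for any two approximants. We enlarge $M$ so that $g_0^{-1}g_k$ is $M$-bi-Lipschitz and $\norm{(g_0^{-1}g_k)^*I}_{r_k}\le M$ for all $k$.

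Let $M'$ be given by Lemma~\ref{round}. Fix $K=K(L)$ so that Corollary~\ref{thin} applies with the parameters $(M,\kappa(M))$ and also with $(M',\kappa(M'))$.

\textbf{Step 2.} \emph{Two rounds.} Put
\[
a_j=r_{(2j-2)K},\qquad b_j=r_{(2j-1)K},\qquad B_j=g_{(2j-1)K}^{-1}\,g_{2jK}.
\]
Let $A_{j,s}$ be the block that ends at $g_{(2j-2)K}^{-1}g_{(2j-1)K}$. Then $F_j=g_0^{-1}g_{(2j-1)K}$, and Lemma~\ref{round} applies with $T=K$. It joins $g_0^{-1}g_{2nK}$ to $F_n'=\rho_1B_1\cdots\rho_nB_n$.

Next, follow the block that ends at $B_j$ by the family in Lemma~\ref{round}(ii). This gives an $M'$-isotopy between $b_j$ and $a_{j+1}$ that ends at $\rho_jB_j$. Apply Lemma~\ref{round} to these isotopies, with the constant $M'$, with $T=K+1$, with the gauges $b_1\ge a_2\ge\dots\ge a_{n+1}\ge b_{n+1}$, and with identity mappings in the role of $B_j$. Hypothesis (b) is conclusion (iii) of the first round. By (iv), we obtain a path from $F_n'$ to the identity.

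Thus the identity is joined to $g_0^{-1}g_{2nK}$ by a path $\Phi_s$ satisfying~\eqref{length}, with $C=C(L)$ independent of $n$ and $r_0$.

\textbf{Step 3.} \emph{The limit.} Composing with rigid motions, we normalize the path by $\Phi_s(0)=0$ and $\Phi_s(1)>0$. Then~\eqref{length} makes the normalized paths locally equicontinuous in $(x,s)$. Let $r_0\to\infty$, and choose $n$ so that $2^{-2nK}r_0\to0$. Then $g_{2nK}\to f$ uniformly. Since $\abs{D^2(g_0^{-1})}\le C/r_0$, a subsequence of $g_0^{-1}-g_0^{-1}(0)$ converges to a linear mapping.

By the Arzel\`a--Ascoli theorem we obtain a path satisfying~\eqref{length} from the identity to $Af$, where $A$ is a sense-preserving affine $L_1$-bi-Lipschitz mapping. The polar decomposition joins $A$ to the identity by a path of length at most $\log L_1$. Composing this path with $f$ completes the proof.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor}]
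A reflection is an isometry, so we may assume that the mapping preserves orientation. In the plane, take $\phi_i=f_{i/N}\circ f_{(i-1)/N}^{-1}$ with $N=\lceil C/\log(1+\varepsilon)\rceil$.

On the sphere we may also assume $f(\infty)=\infty$. The chordal distance is
\[
\frac{2\abs{x-y}}{(1+\abs x^2)^{1/2}(1+\abs y^2)^{1/2}} .
\]
This formula shows that $f$ is $L^3$-bi-Lipschitz in the Euclidean metric and that $\abs{f(0)}\le L$. It also shows that a Euclidean $\Lambda$-bi-Lipschitz mapping fixing $0$ is chordally $\Lambda^3$-bi-Lipschitz. Apply Theorem~\ref{main} to $f-f(0)$, normalize the isotopy by $f_s(0)=0$, and subdivide it as before. Finally, split the translation by $f(0)$ into at most $C(L)/\varepsilon$ equal translations.
\end{proof}

\section{Open questions}

Our constant $C(L)$ comes in part from compactness arguments.

\begin{question}
How does the best constant in Theorem~\ref{main} depend on $L$? Does it tend to $0$ as $L\to1$?
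\end{question}

The corrections in Lemma~\ref{reset} change the Jacobian.

\begin{question}
If $f$ preserves area, can the factors in~\eqref{fact} be chosen to preserve area?
\end{question}

The dimension enters our proof through the replacement operator, the Beltrami equation and Lemma~\ref{line}. That lemma fails in space, where a mapping may twist about a line that it fixes.

\begin{question}
Does~\eqref{fact} hold for bi-Lipschitz homeomorphisms of $\R^3$?
\end{question}

\end{document}
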